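\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[Sums of Ahlfors-regular sets]{The Hausdorff dimension of arithmetic sums of Ahlfors-regular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A80 (primary) 11B30, 94A17 (secondary)}
\keywords{Ahlfors-regular sets, projections, Hausdorff dimension, entropy}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Ad}{\dim_{\mathrm{A}}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bW}{\mathbf{W}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
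\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
For closed Ahlfors-regular sets $A,B\subset\R$ of dimensions $\alpha$ and $\beta$, we show that
\[ \Hd[A+\theta B]=\min\{\alpha+\beta,1\} \]
outside a set of parameters $\theta$ of Hausdorff dimension zero. The corresponding statement for projections of Ahlfors $s$-regular planar sets is true for $s\le\frac12$ and for $s\ge\frac32$, but false for $\frac34<s<\frac54$. This answers a question of Orponen in the negative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The main result of this paper determines the dimension of a sum of two Ahlfors-regular sets, up to a zero-dimensional set of dilations:

\begin{thm}\label{t:sum}
Let $A,B\subset\R$ be non-empty closed Ahlfors-regular sets of dimensions $\alpha,\beta\in[0,1]$. There is a set $E\subset\R$ with $\Hd E=0$ such that
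\[ \Hd[A+\theta B]=\min\{\alpha+\beta,1\},\qquad \theta\in\R\setminus E. \]
\end{thm}

Under the same hypotheses, Orponen \cite{O22} proved the lower bound $\alpha+\beta\cdot\frac{1-\alpha}{2-\alpha}$. For $\alpha=\beta=\frac12$, for example, Theorem \ref{t:sum} replaces $\frac23$ by $1$. A $\delta$-discretised version, with a power saving in the size of the exceptional set, is given in Theorem \ref{t:main}.

Let us compare Theorem \ref{t:sum} with other earlier work. Write $\pi_\theta(x,y)=x+\theta y$, so that $A+\theta B=\pi_\theta(A\times B)$. For $K\subset\R^2$, consider the statement
\begin{equation}\label{e:zero}
\Hd\{\theta\in\R:\Hd\pi_\theta(K)<\min\{\Hd K,1\}\}=0.
\end{equation}
Hochman \cite{Ho1} proved \eqref{e:zero} for self-similar sets without rotations. For general Borel sets it fails badly: the sharp estimate, due to Ren and Wang \cite{RW}, only gives $\Hd\pi_\theta(K)\ge\frac12\Hd K$ outside a zero-dimensional set. In \cite[Question 1]{O22}, Orponen asked whether \eqref{e:zero} holds for all Ahlfors-regular sets.

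Three later results come close to this question. Orponen \cite{O24} proved the analogue of \eqref{e:zero} for Ahlfors-regular sets in which $\pi_\theta(K)$ is measured by upper box dimension. Wu \cite{Wu} obtained packing dimension, with only countably many exceptions. These two theorems do not bound $\Hd\pi_\theta(K)$; the obstruction is discussed in the introduction of \cite{O24}. Most recently, Orponen and Shmerkin \cite{OS}, and Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}, showed that the exceptional set in \eqref{e:zero} is null for every uniformly perfect measure. This does not give \eqref{e:zero} either, since a set of positive dimension need not carry such a measure. To my knowledge, the bound in \cite{O22} was the best one recorded in the setting of Theorem \ref{t:sum}.

Our method also applies to planar sets which are not products.

\begin{thm}\label{t:plane}
Let $K\subset\R^2$ be a closed Ahlfors $s$-regular set. If $s\le\frac12$ or $s\ge\frac32$, then \eqref{e:zero} holds. If $1\le s\le\frac32$, then $\Hd\pi_\theta(K)\ge s-\frac12$ outside a set of parameters $\theta$ of Hausdorff dimension zero.
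\end{thm}

Some restriction on $s$ is necessary, so the answer to \cite[Question 1]{O22} is negative:

\begin{thm}\label{t:counter}
Let $\frac34<s<\frac54$ and $u>\max\{\frac34,s-\frac14\}$. There exist a compact Ahlfors $s$-regular set $K\subset\R^2$ and a compact set $E\subset[0,1]$ with $\Hd E>0$ such that $\pi_\theta(K)$ has lower box dimension at most $u$ for all $\theta\in E$. In particular, \eqref{e:zero} can fail for every $s\in(\frac34,\frac54)$.
\end{thm}

Thus the theorems of \cite{O24,Wu} do not extend to Hausdorff dimension, and Theorem \ref{t:sum} is not a consequence of the regularity of $A\times B$ alone. Two earlier constructions are related to Theorem \ref{t:counter}. Orponen \cite{O15} found an Ahlfors $1$-regular set whose exceptional set contains a dense $G_\delta$ set. Orponen and Ren \cite{OR} gave single-scale examples with many exceptional directions, in which the regularity constant is allowed to be $\delta^{-\epsilon}$. I have not been able to decide the remaining values of $s$:

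\begin{question}
Does \eqref{e:zero} hold for all Ahlfors $s$-regular sets if $s\in(\frac12,\frac34]\cup[\frac54,\frac32)$?
\end{question}

\subsection{Proof outline}
This subsection is only heuristic. Assume $\alpha+\beta\le1$, and let $X$ be a random point in a typical magnification of $A\times B$. We attach two numbers to the projection $\pi_\theta X$ at resolution $2^{-l}$. The first is its entropy, $hl$. The second is the entropy $\rho l$ of the largest approximate group under which $\pi_\theta X$ is almost invariant. As $l$ grows, $h$ essentially increases, and while $h$ stays constant, $\rho$ essentially decreases. In a set of directions of positive dimension, we can therefore find $\theta,\theta'$ with $|\theta-\theta'|\sim2^{-l}$ for which neither number changes between the resolutions $2^{-l}$ and $2^{-2l}$.

Let $G,G'$ be the invariance groups of the two projections at resolution $2^{-2l}$. Then $\pi_\theta^{-1}(G)\cap\pi_{\theta'}^{-1}(G')$ is a planar approximate group at resolution $2^{-l}$, with $2^{2\rho l}$ elements in the unit square. The key step is to show that $X$ occupies only $2^{(h-\rho)l}$ of its cosets. If there were more, the difference $\pi_{\theta'}X-\pi_\theta X$ would produce new symmetries of $\pi_\theta X$, against the maximality of $\rho$.

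On the other hand, an approximate group looks like a point, a line or the whole plane at most scales. By regularity, $A\times B$ can then contain only $2^{(\alpha+\beta)\rho l}\le2^{\rho l}$ points of each coset. Hence $X$ has entropy at most $hl$, which means that the projection loses nothing.

The comparison of two $\delta^{1/2}$-close directions at resolution $\delta$, at a pigeonholed scale, is taken from \cite{O20,O22}. Wu \cite{Wu} compares the entropies of nearby projections in a similar way. The new ingredients are the second monotone quantity $\rho$ and the planar group. To define $\rho$, we use an entropy analogue of the symmetry sets of Tao and Vu \cite[Chapter 2]{TV}, and we work with conditionally independent copies as in \cite{Tao}. The structure of approximate groups is handled by Hochman's central limit argument \cite{Ho1,Ho2}. We prove the version we need in Section \ref{s:group}.

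\subsection{Notation}
The constants in $O(\cdot)$, $\lesssim$ and $\sim$ are absolute. The least number of balls of radius $r$ covering $K$ is $N_r(K)$, and $K(r)$ is the open $r$-neighbourhood of $K$. Hausdorff content is denoted $\mathcal H^\tau_\infty$, and Assouad dimension $\Ad$. Logarithms are in base $2$.

\section{Definitions and entropy estimates}

Random variables take finitely many values unless stated otherwise, and we enlarge the probability space when convenient. Shannon entropy and mutual information are denoted $H$ and $I$. For $z\in\R$ or $z\in\R^2$, write $[z]_m=2^{-m}\lfloor2^mz\rfloor$, coordinatewise, and set
\[ H_m(X\mid S):=H([X]_m\mid S). \]
Besides the chain rule and the data processing inequality, we use four elementary facts. The first one will usually be applied without comment.

\begin{itemize}
\item[(E1)] If each value of $S$ is compatible with $O(1)$ values of $S'$, then $H(S'\mid S)=O(1)$. Hence $H_m(X\mid S)$ changes by $O(1)$ if we add such an $S'$ to the conditioning. The same is true if we perturb $X$ by $O(2^{-m})$, translate $X$ by a function of $S$, or apply an $O(1)$-bi-Lipschitz map to $X$.
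\item[(E2)] If $f,g$ are functions of $X$, then $H(f\mid g,Y)\ge H(f\mid g)-I(X;Y)$.
\item[(E3)] If $\E|X|^2\lesssim4^{-m}$, then $H_m(X)=O(1)$. To see this, apply Gibbs' inequality to $2^m[X]_m$, with lattice weights proportional to $2^{-|z|^2}$.
\item[(E4)] For $m,n\ge1$,
\[ \frac1m\sum_{j=0}^{n-1}H_{j+m}(X\mid[X]_j,S)=H_n(X\mid[X]_0,S)+O(m). \]
Indeed, the sum telescopes, and $j\mapsto H_j(X\mid S)$ has increments in $[0,2]$.
\end{itemize}

A closed set $K$ is \emph{Ahlfors $s$-regular} if $C^{-1}r^s\le\mathcal H^s(K\cap B(z,r))\le Cr^s$ for some $C\ge1$, all $z\in K$, and all $0<r<\operatorname{diam}K$. We only use two consequences of this: $\Hd K=s$, and $K$ is \emph{upper $s$-regular}. The latter means that $N_r(K\cap B(z,R))\le C'(R/r)^s$ for some $C'$, all $z$, and all $0<r\le R$.

The next definition lets us treat Theorems \ref{t:sum} and \ref{t:plane} together. A line is \emph{steep} if its direction $(e_1,e_2)$ satisfies $|e_1|\le2|e_2|$.

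\begin{definition}[Thin sets]\label{d:thin}
Let $b\in[0,\frac12]$, $\sigma\in[0,1]$ and $C\ge1$. A set $K\subset\R^2$ is \emph{$(b,\sigma,C)$-thin} if, for all $z\in\R^2$ and $0<r\le R$,
\begin{align*}
N_r(K\cap B(z,R))&\le C(R/r)^{\sigma+1},\\
N_r(K\cap B(z,R)\cap\ell(r))&\le C(R/r)^{\sigma+1-b}&&\text{for all lines }\ell,\\
N_r(K\cap B(z,R)\cap\ell(r))&\le C(R/r)^{\sigma+b}&&\text{for all steep lines }\ell.
\end{align*}
\end{definition}

Subsets, translates and dilates of a thin set are thin with the same parameters.

\begin{ex}\label{x:product}
Let $A,B\subset\R$ be upper $\alpha$- and $\beta$-regular, where $0\le\beta\le\alpha\le1$. A steep line is a $2$-Lipschitz graph over the $y$-axis, and any other line is such a graph over the $x$-axis. So $A\times B$ satisfies the three bounds above with the exponents $\alpha+\beta$, $\alpha$ and $\beta$. It is therefore thin with
\[ \sigma=\max\{\alpha+\beta-1,0\}\quad\text{and}\quad b=\beta-\sigma=\min\{\beta,1-\alpha\}\le\tfrac12. \]
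\end{ex}

\begin{ex}\label{x:plane}
An upper $s$-regular set $K\subset\R^2$ satisfies the three bounds with the exponents $s$, $\min\{s,1\}$ and $\min\{s,1\}$. It is therefore thin with
\[ b=\tfrac12\quad\text{and}\quad\sigma=\max\{0,\ \min\{s,1\}-\tfrac12,\ s-1\}. \]
\end{ex}

\section{Discretised version of the main theorem}

\begin{thm}\label{t:main}
For $C\ge1$ and $\epsilon,\tau\in(0,1)$, there exist $\eta>0$ and $n_0$ such that the following holds for $\delta=2^{-n}$, $n\ge n_0$. Let $K\subset[0,1)^2$ be a $(b,\sigma,C)$-thin Borel set, and let $t\ge0$. Let $\mu$ be a Borel probability measure on $K$ which gives mass at most $\delta^t$ to every dyadic $\delta$-square. Let $E$ be the set of $\theta\in[0,1)$ for which there is a Borel set $F_\theta\subset K$ with
\[ \mu(F_\theta)\ge\delta^\eta\quad\text{and}\quad N_\delta(\pi_\theta(F_\theta))\le\delta^{-(t-\sigma-\epsilon)}. \]
Then $\mathcal H^\tau_\infty(E)\le\delta^\eta$.
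\end{thm}

\begin{cor}\label{c:thin}
If $K\subset\R^2$ is a $(b,\sigma,C)$-thin Borel set, then $\Hd\pi_\theta(K)\ge\Hd K-\sigma$ for all $\theta\in[0,1)$ outside a set of Hausdorff dimension zero.
\end{cor}

\begin{proof}
Fix $0<t<\Hd K$ and $\epsilon,\tau\in(0,1)$. Passing to a subset and translating, we may assume $K\subset[0,1)^2$. Frostman's lemma \cite[Theorem 8.8]{Ma} gives a measure $\mu$ satisfying the hypothesis of Theorem \ref{t:main} for all large $n$. Let $E_n$ be the corresponding sets of directions.

Suppose $\Hd\pi_\theta(K)<u:=t-\sigma-\epsilon$. For any $n_1\ge2$, we can cover $\pi_\theta(K)$ by dyadic intervals $I$ of length at most $2^{-n_1}$ with $\sum|I|^u\le1$. For some $n\ge n_1$, the intervals of length $2^{-n}$ carry $\pi_\theta\mu$-measure at least $n^{-2}$, and there are at most $2^{nu}$ of them. If $n_1$ is large, this shows that $\theta\in E_n$. Thus $\theta\in\limsup_nE_n$. This set has zero $\mathcal H^\tau_\infty$-content, because $\sum2^{-\eta n}<\infty$. Now let $\tau\to0$, and then let $\epsilon\to0$ and $t\to\Hd K$ along sequences.
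\end{proof}

\begin{proof}[Proof of Theorems \ref{t:sum} and \ref{t:plane}, assuming Theorem \ref{t:main}]
The maps $(x,y)\mapsto(x,\lambda y)$, $\lambda\in\Z\setminus\{0\}$, preserve dimension, upper regularity and product structure. So it is enough to consider $\theta\in[0,1)$. In Theorem \ref{t:sum}, we may first arrange that $\beta\le\alpha$, since $A+\theta B=\theta(B+\theta^{-1}A)$ for $\theta\ne0$. Also $\Hd(A\times B)=\alpha+\beta$. The lower bounds now follow from Corollary \ref{c:thin} and Examples \ref{x:product} and \ref{x:plane}. The upper bound in Theorem \ref{t:sum} holds because $\pi_\theta$ is Lipschitz.
\end{proof}

\begin{remark}
Only upper regularity was used to verify thinness. Letting $\sigma\to0$, we get $\Hd\pi_\theta(K)=\Hd K$ outside a zero-dimensional set for every Borel set $K$ with $\Ad K\le\frac12$. The same holds for every Borel set $K\subset A\times B$, provided that $\Ad A+\Ad B\le1$.
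\end{remark}

\subsection{Proof of Theorem \ref{t:main}}
We deduce the theorem from a statement about boundedly many directions.

\begin{definition}[Trees]
Let $N,M,m_0$ be positive integers, and put $m_i=M^{3i}m_0$. A family $\{\theta_\omega:\omega\in\{0,1\}^N\}\subset[0,1)$ is an \emph{$(N,M,m_0)$-tree} if
\[ 2^{-m_i/M}\le|\theta_\omega-\theta_{\omega'}|\le2^{-Mm_{i-1}} \]
whenever $i\in\{1,\ldots,N\}$ is the first coordinate in which $\omega$ and $\omega'$ differ.
\end{definition}

\begin{proposition}\label{p:tree}
For $C\ge1$ and $\epsilon\in(0,1)$, there exist $N$ and $M_0$ with the following property. Let $M\ge M_0$, $m_0\ge M$ and $n\ge Mm_N$, and let $\{\theta_\omega\}$ be an $(N,M,m_0)$-tree. If $\bX$ takes values in a $(b,\sigma,C)$-thin subset of $[0,1)^2$, then
\[ \max_\omega H_n(\pi_{\theta_\omega}\bX)\ge H_n(\bX)-(\sigma+\epsilon)n. \]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
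Take $N,M_0$ from Proposition \ref{p:tree} with $\epsilon/2$ in place of $\epsilon$, and fix an integer $M\ge\max\{M_0,10/\tau\}$. Put
\[ m_0=\lceil\eta n\rceil,\qquad p_i=Mm_{i-1},\qquad q_i=m_i/M=Mp_i. \]
Choose $\eta$ so small that $2^{N+1}p_{N+1}\le\epsilon n/4$ for large $n$. Then also $m_0\ge M$ and $n\ge Mm_N$ for large $n$.

Suppose $\mathcal H^\tau_\infty(E)>\delta^\eta$. Apply Frostman's lemma to the union of the closed dyadic $\delta$-intervals meeting $E$, and move the mass of each interval to a point of $E$ in it. This gives a finitely supported probability measure $\nu$ on $E$ with $\nu(I)\lesssim\delta^{-\eta}|I|^\tau$ for all intervals of length $|I|\ge\delta$. In particular, for large $n$,
\begin{equation}\label{e:small}
\nu(I)<2^{-2p_i-2}\qquad\text{if }|I|=2^{-q_i},\quad1\le i\le N.
\end{equation}

We claim that every set $\Theta$ with $\nu(\Theta)\ge2^{-p_i}$ has two subsets of measure at least $2^{-p_{i+1}}$ such that all distances between them lie in $[2^{-q_i},2^{-p_i}]$. Indeed, choose a dyadic interval $I$ of length $2^{-p_i}$ with $\nu(\Theta\cap I)\ge2^{-2p_i}$, and split it into dyadic intervals $I'$ of length $2^{-q_i}$. Those with $\nu(\Theta\cap I')<2^{-p_{i+1}}$ contribute at most $2^{q_i-p_{i+1}}\le2^{-2p_i-1}$. By \eqref{e:small}, at least three other intervals remain. Two of these are non-adjacent, which proves the claim.

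For $z\in K$, let $\Theta_z=\{\theta\in\operatorname{spt}\nu:z\in F_\theta\}$. Since $\int\nu(\Theta_z)\,d\mu(z)\ge\delta^\eta\ge2\cdot2^{-p_1}$, we have $\nu(\Theta_z)\ge2^{-p_1}$ on a set of $\mu$-measure at least $2^{-p_1}$. For such $z$, iterating the claim gives sets $\Theta_{z,\omega}\subset\Theta_z$, $\omega\in\{0,1\}^N$, each of measure at least $2^{-p_{N+1}}$, such that every choice of points $\theta_\omega\in\Theta_{z,\omega}$ is a tree. So $2^N$ independent samples from $\nu$ form a tree inside $\Theta_z$ with probability at least $2^{-2^Np_{N+1}}$. By Fubini's theorem, there is a tree for which $F:=\bigcap_\omega F_{\theta_\omega}$ satisfies
\[ \mu(F)\ge2^{-p_1-2^Np_{N+1}}\ge\delta^{\epsilon/4}. \]

Pick one point of $F$ from each dyadic $\delta$-square meeting $F$, and let $\bX$ be uniformly distributed on these points. Then $H_n(\bX)\ge(t-\epsilon/4)n$, while $H_n(\pi_{\theta_\omega}\bX)\le(t-\sigma-\epsilon)n+O(1)$ for all $\omega$. For large $n$, this contradicts Proposition \ref{p:tree}.
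\end{proof}

\section{Proof of Proposition \ref{p:tree}}

Thinness is only used through the next proposition, which is proved in Section \ref{s:group}. Informally, it bounds the intersection of a thin set with a coset of an approximate group. For a random variable $W$ in $\R^2$ with an independent copy $\widetilde W$, write
\[ d(W):=H(W-\widetilde W)-H(W)\ge0. \]

\begin{proposition}\label{p:group}
For $C\ge1$ and $\epsilon\in(0,1)$, there exists $\Gamma\ge1$ with the following property. Let $X$ take values in a $(b,\sigma,C)$-thin subset of $[0,1)^2$, and let $W$ take values in $\R^2$. Their joint law is arbitrary. Then, for all $\theta\in[0,1]$ and $l\ge1$,
\begin{align*}
H_l(X\mid[X+W]_l)\le{}&(\sigma+\epsilon)l+bH_l(W\mid[W]_0)\\
&+(1-2b)H_l(\pi_\theta W)+\Gamma(d(W)+1).
\end{align*}
\end{proposition}

\subsection{Choice of constants}\label{s:constants}
It suffices to prove Proposition \ref{p:tree} with $O(\epsilon)$ in place of $\epsilon$. Let $\Gamma=\Gamma(C,\epsilon)$ be as above. Let $c>0$ be a small absolute constant; no implicit constant below depends on $c$. Define, in this order,
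\begin{gather*}
\kappa=\epsilon/\Gamma,\qquad N_1=\lceil30/\kappa\rceil,\qquad\zeta_0=c\kappa,\qquad\zeta_k=\zeta_{k-1}^8,\qquad\zeta=\zeta_{N_1},\\
N_2=\lceil30/\zeta\rceil,\qquad N=N_1N_2,\qquad M_0=\lceil N_2/(c\zeta)\rceil.
\end{gather*}
Fix $M,m_0,n$, the tree, and $\bX$ as in Proposition \ref{p:tree}.

\subsection{Magnifying at a random scale}
Let $J$ be uniform on $\{0,\ldots,n-1\}$ and independent of $\bX$. For integers $0\le a\le n$, set
\[ Q_a=(J+a,[\bX]_{J+a})\quad\text{and}\quad X_a=2^{J+a}(\bX-[\bX]_{J+a})\in[0,1)^2. \]
Abbreviate $Q=Q_0$ and $X=X_0$. Given $Q$, the variable $X$ takes values in a $(b,\sigma,C)$-thin set. The variables $Q_a$ and $(Q,[X]_a)$ determine each other, and $X=[X]_a+2^{-a}X_a$.

The law of $(Q_a,X_a)$ depends little on $a$. Indeed, the value $Q_a=(j,z)$ has probability $\frac1n\mathbb P([\bX]_j=z)$ for $a\le j<a+n$, and the law of $X_a$ given this value does not depend on $a$.

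For $\theta\in[0,1)$ and $m\ge1$, define
\[ U_\theta=\pi_\theta X\in[0,2)\quad\text{and}\quad h_\theta(m)=\tfrac1mH_m(U_\theta\mid Q)\in[0,2]. \]
The preceding remarks give
\begin{equation}\label{e:shift}
H_{a+m}(U_\theta\mid Q_a)=H_m(\pi_\theta X_a\mid Q_a)+O(1)=mh_\theta(m)+O(1+am/n).
\end{equation}

\begin{lemma}\label{l:h}
For $1\le m\le m'\le n$,
\begin{align}
h_\theta(m')&\ge h_\theta(m)-O(\tfrac1m+\tfrac m{m'}+\tfrac{m'}n),\label{e:hmono}\\
\tfrac1n\bigl(H_n(\bX)-H_n(\pi_\theta\bX)\bigr)&\le\tfrac1mH_m(X\mid Q)-h_\theta(m)+O(\tfrac1m+\tfrac mn).\label{e:global}
\end{align}
\end{lemma}

\begin{proof}
Let $a$ range over $0,m,\ldots,(\lfloor m'/m\rfloor-1)m$. Since $Q_a$ determines $U_\theta$ up to $O(2^{-a})$,
\[ m'h_\theta(m')\ge\sum_aH_{a+m}(U_\theta\mid[U_\theta]_a,Q)\ge\sum_a\bigl(H_{a+m}(U_\theta\mid Q_a)-O(1)\bigr). \]
Now \eqref{e:hmono} follows from \eqref{e:shift}. Next, (E4) gives $\frac1mH_m(X\mid Q)=\frac1nH_n(\bX)+O(\frac mn)$. It also gives
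\[ h_\theta(m)\le\frac1{nm}\sum_{j=0}^{n-1}H_{j+m}(\pi_\theta\bX\mid[\pi_\theta\bX]_j)+O(\tfrac1m)\le\tfrac1nH_n(\pi_\theta\bX)+O(\tfrac1m+\tfrac mn). \]
Together these prove \eqref{e:global}.
\end{proof}

\subsection{Symmetries of the projections}

\begin{definition}[Symmetries]
Let $U$ be a real random variable, and let $P$ be any random variable. An \emph{$(m,\eta)$-symmetry of $U$ over $P$} is a real random variable $Y$ such that
\begin{itemize}
\item[(S1)] $(P,[U]_m+Y)$ has the same law as $(P,[U]_m)$, and
\item[(S2)] $I([U]_m;Y\mid P)\le\eta m$.
\end{itemize}
Its \emph{size} is $H(Y\mid[U]_m,P)$. The largest possible size is denoted $\Sym_{m,\eta}(U\mid P)$.
\end{definition}

By (S1), a symmetry takes values in a fixed finite subset of $2^{-m}\Z$. Since $Y=0$ is a symmetry, the maximum exists by compactness. It depends only on the law of $(P,[U]_m)$, is non-decreasing in $\eta$, and is at most $H_m(U\mid P)$. We set
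\[ \rho_\theta(m,\eta)=\tfrac1m\Sym_{m,\eta}(U_\theta\mid Q)\in[0,2]. \]
A symmetry $Y$ of $U_\theta$ over $Q$ will always be taken conditionally independent of $X$ given $(Q,[U_\theta]_m)$. Then its size is $H(Y\mid X,Q)$, and $I(X;Y\mid Q)\le\eta m$.

The next lemma bounds the entropy of any variable which can be added to $U$ at a small cost in entropy.

\begin{lemma}\label{l:test}
Let $U,Y$ be real random variables, let $S$ determine $P$, and let $\eta m\ge2$. Assume that
\begin{equation}\label{e:cost}
H_m(U\mid P)+H_m(U+Y\mid S)-2H_m(U\mid Y,S)\le\eta m/2.
\end{equation}
Then $H_m(Y\mid S)\le\Sym_{m,\eta}(U\mid P)+\eta m$.
\end{lemma}

\begin{proof}
Replace $U,Y$ by $[U]_m,[Y]_m$. This increases the left side of \eqref{e:cost} by at most $1$. With $V=U+Y$, we then have
\begin{equation}\label{e:cost2}
I(U;Y,S\mid P)+I(V;Y\mid S)\le\eta m.
\end{equation}
Let $(U^*,Y^*)$ be a conditionally independent copy of $(U,Y)$ given $(V,S)$. The variable $U^*-U=Y-Y^*$ satisfies (S1). It also satisfies (S2), by \eqref{e:cost2} and the inequalities
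\begin{align*}
I(U;Y-Y^*\mid P)&\le I(U;Y,S\mid P)+I(U;Y^*\mid Y,S),\\
I(U;Y^*\mid Y,S)&\le I(U,Y;Y^*\mid S)=I(V;Y^*\mid S)=I(V;Y\mid S).
\end{align*}
Its size is
\[ H(U^*\mid U,P)\ge H(U^*\mid U,V,S)=H(Y\mid V,S)\ge H(Y\mid S)-\eta m, \]
again by \eqref{e:cost2}.
\end{proof}

We also need this for the scales between $2^{-a}$ and $2^{-a-m}$.

\begin{lemma}\label{l:test2}
Let $U=U_\theta$, let $Y$ be a real random variable, let $S$ determine $Q_a$, and let $\eta m\ge1/c$. Assume that
\begin{equation}\label{e:cost3}
H_{a+m}(U\mid Q_a)+H_{a+m}(U+Y\mid S)-2H_{a+m}(U\mid Y,S)\le\eta m/4.
\end{equation}
Then $H_{a+m}(Y\mid S)\le(\rho_\theta(m,\eta)+\eta+2a/n)m$.
\end{lemma}

\begin{proof}
By (E1), Lemma \ref{l:test} applies to $\pi_\theta X_a$ and $2^aY$, with $P=Q_a$. So it suffices to show that
\[ \Sym_{m,\eta}(\pi_\theta X_a\mid Q_a)\le\Sym_{m,\eta}(\pi_\theta X\mid Q)+2am/n. \]
A symmetry over $Q_a$ consists of one coupling for each value $(j,z)$ with $a\le j<a+n$. Keep the couplings with $j<n$, and use the zero symmetry for $0\le j<a$. This defines a symmetry over $Q$, since the mutual information in (S2) does not increase. The discarded values have total probability $a/n$, and the size conditional on each of them is at most $m+1\le2m$.
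\end{proof}

We can now show that $\rho_\theta$ is almost decreasing on any range where $h_\theta$ is almost constant.

\begin{lemma}\label{l:rho}
Let $0<\eta\le c$. If $\frac1m+\frac m{m'}+\frac{m'}n\le\eta^2$ and $h_\theta(m')\le h_\theta(m)+\eta^2$, then
\[ \rho_\theta(m',\eta^2)\le\rho_\theta(m,\eta)+O(\eta). \]
\end{lemma}

\begin{proof}
Let $Y$ be an $(m',\eta^2)$-symmetry of $U=U_\theta$ over $Q$ of largest size. Put $k=\lfloor m'/m\rfloor$, and let $a$ range over $0,m,\ldots,(k-1)m$. Let $D_a$ be the left side of \eqref{e:cost3} for $S=S_a:=(Q_a,[Y]_a)$. Then $D_a\ge-O(1)$, and
\[ D_a=H_{a+m}(U+Y\mid S_a)-H_{a+m}(U\mid Q_a)+2I([U]_{a+m};Y\mid Q_a). \]
We sum the three terms separately. Since $S_a$ determines $U+Y$ up to $O(2^{-a})$, the chain rule and (S1) give
\[ \sum_aH_{a+m}(U+Y\mid S_a)\le H_{m'}(U+Y\mid Q)+O(k)=m'h_\theta(m')+O(k). \]
By \eqref{e:shift}, we have $\sum_aH_{a+m}(U\mid Q_a)=m'h_\theta(m)+O(\eta^2m')$. Finally,
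\[ \sum_aI([U]_{a+m};Y\mid Q_a)\le\sum_aI(Q_{a+m};Y\mid Q_a)+O(k)\le I(X;Y\mid Q)+O(k). \]
Since $k\le\eta^2m'$, it follows that $\sum_aD_a\le O(\eta^2m')$.

By Markov's inequality, \eqref{e:cost3} holds for all but $O(\eta k)$ values of $a$. Use Lemma \ref{l:test2} when it holds, and the trivial bound $H_{a+m}(Y\mid S_a)\le m$ otherwise. Since $Y\in2^{-m'}\Z\cap[-2,2]$, we get
\begin{align*}
m'\rho_\theta(m',\eta^2)=H(Y\mid X,Q)&\le\sum_aH_{a+m}(Y\mid S_a)+O(m)\\
&\le(\rho_\theta(m,\eta)+O(\eta))m'.\qedhere
\end{align*}
\end{proof}

\subsection{Pigeonholing two stable directions}
We call $\theta$ \emph{$(l,\eta)$-stable} if
\begin{equation}\label{e:stable}
h_\theta(2l)\le h_\theta(l)+\eta^2\quad\text{and}\quad\max\{\rho_\theta(l,\eta),\rho_\theta(2l,\eta)\}\le\rho_\theta(2l,\eta^2)+\kappa.
\end{equation}

\begin{lemma}\label{l:stable}
There exist $\eta\in(0,c\kappa]$, an integer $l$ with $\frac1l+\frac ln\le\eta^2$, and two $(l,\eta)$-stable directions $\theta,\theta'$ in the tree such that $2^{-l-1}<|\theta-\theta'|\le2^{-l}$.
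\end{lemma}

\begin{proof}
Write each level $i\in\{1,\ldots,N\}$ as $i=uN_1+k$, with $0\le u<N_2$ and $1\le k\le N_1$. We say that $i$ belongs to block $u$. The \emph{scales} of a block are the numbers $m_{i-1}$ and $m_i$, and the integers in $[Mm_{i-1},2m_i/M]$, as $i$ ranges over the block. Note that
\begin{equation}\label{e:sep}
m_0\le m\le2m'/M\ \text{ and }\ m'\le m_N\quad\Longrightarrow\quad\tfrac1m+\tfrac m{m'}+\tfrac{m'}n\le\tfrac4M\le\zeta.
\end{equation}

Fix a direction $\theta$. Call block $u$ \emph{flat} if $h_\theta(m_{(u+1)N_1})-h_\theta(m_{uN_1})\le\zeta/2$. These $N_2$ differences add up to at most $2$, and each is at least $-O(1/M)\ge-1/N_2$ by \eqref{e:hmono}. So at most $6/\zeta\le N_2/5$ blocks are not flat.

Consider a flat block $u$. Comparing each of its scales with the first and the last one by \eqref{e:hmono}, we see that $h_\theta$ varies by at most $\zeta/2+O(1/M)\le\zeta$ over its scales. Hence Lemma \ref{l:rho} applies to any two of these scales which are separated as in \eqref{e:sep}, and to any parameter in $[\sqrt\zeta,c]$. In particular, the numbers
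\[ r_k:=\rho_\theta(m_{uN_1+k},\zeta_k)\in[0,2],\qquad0\le k\le N_1, \]
satisfy $r_k\le r_{k-1}+O(\zeta_{k-1})$. These errors add up to at most $1$. Therefore $r_{k-1}\le r_k+\kappa/2$ for all but $6/\kappa\le N_1/5$ values of $k$. When the block is flat and this inequality holds, call the level $i=uN_1+k$ \emph{good for $\theta$}. More than half of all levels are good for $\theta$.

Let $i=uN_1+k$ be good for $\theta$, put $\eta=\zeta_{k-1}^2$, and let $l\in[Mm_{i-1},m_i/M]$ be an integer. Then $\eta^4=\zeta_k\ge\zeta$, and Lemma \ref{l:rho} gives
\begin{gather*}
\max\{\rho_\theta(l,\eta),\rho_\theta(2l,\eta)\}\le r_{k-1}+O(\zeta_0),\\
r_k=\rho_\theta(m_i,\eta^4)\le\rho_\theta(2l,\eta^2)+O(\zeta_0).
\end{gather*}
Also $h_\theta(2l)\le h_\theta(l)+\zeta$. So $\theta$ is $(l,\eta)$-stable if $c$ is small. Note that $\eta$ depends only on $i$, and that $\frac1l+\frac ln\le\frac2M\le\eta^2$.

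By double counting, some level $i$ is good for $\theta_\omega$ for more than half of the words $\omega\in\{0,1\}^N$. Two of these words differ in the $i$th coordinate only. Let $\theta,\theta'$ be the corresponding directions. By the definition of a tree, $l=\lfloor-\log|\theta-\theta'|\rfloor$ lies in $[Mm_{i-1},m_i/M]$.
\end{proof}

\subsection{Constructing a planar approximate group}
Fix $\eta,l,\theta,\theta'$ as in Lemma \ref{l:stable}. Exchanging the two directions if necessary, we may assume that
\[ \rho:=\rho_\theta(2l,\eta^2)\le\rho_{\theta'}(2l,\eta^2)=:\rho'. \]
Write $U=U_\theta$, $U'=U_{\theta'}$ and $h=h_\theta(l)$.

\emph{For the rest of this section, all entropies, laws and independence statements are conditional on $Q$, which we omit from the notation.} Thus conditioning on $Q_a$ is written as conditioning on $[X]_a$. We write $f\lessapprox g$ for $f\le g+O(\eta^2l)$, and $f\approx g$ if also $g\lessapprox f$. This absorbs errors of size $O(1+l^2/n)$. Since $\eta\le c$, the hypotheses \eqref{e:cost} and \eqref{e:cost3} hold for $m\in\{l,2l\}$ as soon as their left sides are $\lessapprox0$.

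Let $Y$ and $Y'$ be $(2l,\eta^2)$-symmetries of largest size of $U$ and $U'$, respectively. Let $\widetilde Y,\widetilde Y'$ have the same conditional laws as $Y,Y'$ given $X$, and take all four variables conditionally independent given $X$. Then
\begin{equation}\label{e:indep}
H(Y\mid X)=2\rho l,\qquad H(Y'\mid X)=2\rho'l,\qquad I(X;Y,Y',\widetilde Y,\widetilde Y')\approx0.
\end{equation}
The last relation holds because mutual information with $X$ is subadditive over variables which are conditionally independent given $X$.

Put $Z=U+Y$ and $Z'=U'+Y'$. By (S1), $[Z]_{2l}$ has the law of $[U]_{2l}$, and $[Z']_{2l}$ has the law of $[U']_{2l}$. Since $|U-U'|\le2^{-l}$, the first inequality in \eqref{e:stable} gives
\begin{equation}\label{e:Z}
H_l(Z)\approx H_l(Z')\approx hl,\qquad H_{2l}(Z\mid[Z]_l)\lessapprox hl,\qquad H_{2l}(Z'\mid[Z']_l)\lessapprox hl.
\end{equation}
By \eqref{e:shift}, \eqref{e:indep} and (E2),
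\begin{equation}\label{e:U}
H_l(U\mid Y,Y')\approx hl,\qquad H_{2l}(U\mid[X]_l,Y,Y')\approx H_{2l}(U\mid[X]_l)\approx hl.
\end{equation}

Define $W,\widetilde W\in\R^2$ by
\[ (\pi_\theta W,\pi_{\theta'}W)=(Y,Y')\quad\text{and}\quad(\pi_\theta\widetilde W,\pi_{\theta'}\widetilde W)=(\widetilde Y,\widetilde Y'). \]
The linear map $z\mapsto(\pi_\theta z,\,2^l(\pi_{\theta'}z-\pi_\theta z))$ is $O(1)$-bi-Lipschitz. Since $|Y|\le2$ and $Y,Y'\in2^{-2l}\Z$, it follows that
\begin{equation}\label{e:coord}
\begin{gathered}
H_0(W)\approx H_l(Y'-Y),\qquad H_l(W)\approx H([Y]_l,Y'-Y),\\
H_l(X+W)\approx H([Z]_l,[Z'-Z]_{2l}).
\end{gathered}
\end{equation}

\begin{lemma}\label{l:W}
We have
\begin{align}
H_l(\pi_\theta W)&\le(\rho+O(\kappa))l,\label{e:W1}\\
H_l(W\mid[W]_0)&\ge(2\rho-O(\kappa))l,\label{e:W2}\\
H(W-\widetilde W\mid X)-H(W\mid X)&\le O(\kappa)l.\label{e:W3}
\end{align}
\end{lemma}

\begin{proof}
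Each application of Lemma \ref{l:test} or \ref{l:test2} below is combined with the second inequality in \eqref{e:stable}. Note that $\Sym_{m,\eta}(Z)=\Sym_{m,\eta}(U)$ for $m\le2l$.

By \eqref{e:Z} and \eqref{e:U}, we have $H_l(U)+H_l(Z)-2H_l(U\mid Y)\lessapprox0$. Lemma \ref{l:test} gives $H_l(Y)\le(\rho+O(\kappa))l$, which is \eqref{e:W1}.

Next, apply Lemma \ref{l:test} to $Z$ and $Y'-Y$, with $m=l$. Their sum $U+Y'$ is within $2^{-l}$ of $Z'$, and $H_l(Z\mid Y'-Y)\ge H_l(Z\mid Y,Y')\approx hl$. So \eqref{e:cost} holds, and
\begin{equation}\label{e:W0}
H_0(W)\approx H_l(Y'-Y)\le(\rho+O(\kappa))l.
\end{equation}

Now apply Lemma \ref{l:test2} to $Y$, with $a=m=l$ and $S=([X]_l,[Y]_l)$. Since $S$ determines $Z$ up to $O(2^{-l})$, the hypothesis \eqref{e:cost3} follows from \eqref{e:Z} and \eqref{e:U}. Thus $H(Y\mid[X]_l,[Y]_l)\le(\rho+O(\kappa))l$, and
\[ H_l(Y)\ge H_l(Y\mid X)=H(Y\mid X)-H(Y\mid X,[Y]_l)\ge(\rho-O(\kappa))l. \]
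Consequently,
\[ H([Y]_l,Y'-Y)\ge H_l(Y)+H(Y'\mid X,Y)=H_l(Y)+2\rho'l\ge(3\rho-O(\kappa))l. \]
With \eqref{e:coord} and \eqref{e:W0}, this proves \eqref{e:W2}.

Finally, apply Lemma \ref{l:test} to $Z$ and $\widetilde Y-Y$, with $m=2l$. Here $H_{2l}(Z)=H_{2l}(U+\widetilde Y)=H_{2l}(U)$, while
\[ H_{2l}(Z\mid\widetilde Y-Y)\ge H_{2l}(U\mid Y,\widetilde Y)\approx H_{2l}(U) \]
by \eqref{e:indep}. Hence $H(Y-\widetilde Y)\le(2\rho+O(\kappa))l$. The same argument for $\theta'$ gives $H(Y'-\widetilde Y')\le(2\rho'+O(\kappa))l$. These two differences determine $W-\widetilde W$, and $H(W\mid X)=2(\rho+\rho')l$. This proves \eqref{e:W3}.
\end{proof}

\subsection{Counting the cosets}
The following lemma is the key step mentioned in the outline.

\begin{lemma}\label{l:cosets}
We have $H_l(X+W)\le H_0(W)+(h+\rho+O(\kappa))l$.
\end{lemma}

\begin{proof}
Let $D=[Z'-Z]_{2l}$ and $T=([Z]_l,[D]_l)$. Writing $X=(x,y)$, we have
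\begin{equation}\label{e:D}
Z'-Z=Y'-Y+(\theta'-\theta)y.
\end{equation}
So $H_l(D)\approx H_l(Y'-Y)\approx H_0(W)$. By \eqref{e:coord} and \eqref{e:Z},
\[ H_l(X+W)\approx H(T)+H(D\mid T)\lessapprox hl+H_0(W)+H(D\mid T). \]
It remains to prove that
\begin{equation}\label{e:DT}
H(D\mid T)\le(\rho+O(\kappa))l.
\end{equation}

Let $S=([X]_l,Y,Y',T,D)$. The first three entries determine $Z$ up to $O(2^{-l})$. By \eqref{e:D}, they also determine $Z'-Z$ up to $2^{-2l}$. So they leave $O(1)$ possibilities for $(T,D)$, and \eqref{e:U} gives
\[ H_{2l}(Z\mid S)=H_{2l}(U\mid S)\approx hl. \]
On the other hand, $H_{2l}(Z\mid T)\lessapprox hl$ by \eqref{e:Z}. Therefore
\[ I([Z]_{2l};D\mid T)\le I([Z]_{2l};S\mid T)\approx0. \]

We now resample $D$. Given $([Z]_{2l},T)$, let $D^*$ have the conditional law of $D$ and be independent of all previous variables. Since $(X,S)$ determines $[Z]_{2l}$,
\[ I(X,S;D^*\mid T)=I([Z]_{2l};D^*\mid T)=I([Z]_{2l};D\mid T)\approx0. \]
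By the chain rule, both $I(S;D^*\mid T)$ and $I(X;D^*\mid S)$ are $\approx0$. Hence
\begin{equation}\label{e:Dstar}
H(D^*\mid S)\approx H(D\mid T)\quad\text{and}\quad H_{2l}(U\mid D^*,S)\approx hl.
\end{equation}
Moreover, $Y$ is a function of $S$, and $Y,D^*\in2^{-2l}\Z$. Therefore
\begin{align*}
H_{2l}(U+D^*\mid S)&=H([Z]_{2l}+D^*\mid S)\le H([Z]_{2l}+D^*\mid T)\\
&=H([Z]_{2l}+D\mid T)\approx H_{2l}(Z'\mid T)\lessapprox hl.
\end{align*}
In the last step we used \eqref{e:Z}, and the fact that $T$ determines $Z'$ up to $O(2^{-l})$. Altogether,
\[ H_{2l}(U\mid[X]_l)+H_{2l}(U+D^*\mid S)-2H_{2l}(U\mid D^*,S)\lessapprox0. \]
Lemma \ref{l:test2} with $a=m=l$, and \eqref{e:stable}, give $H(D^*\mid S)\le(\rho+O(\kappa))l$. By \eqref{e:Dstar}, this proves \eqref{e:DT}.
\end{proof}

\subsection{Applying Proposition \ref{p:group}}
By \eqref{e:indep},
\[ H([X]_l,[X+W]_l)\approx H([X]_l,[W]_l)\approx H_l(X)+H_l(W). \]
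So Lemma \ref{l:cosets} gives
\begin{equation}\label{e:lower}
H_l(X\mid[X+W]_l)\ge H_l(X)+H_l(W\mid[W]_0)-(h+\rho+O(\kappa))l.
\end{equation}

For an upper bound, let $X^*$ be a conditionally independent copy of $X$ given $W$. Then $I(X,W;X^*)=I(W;X)\approx0$, so by (E2),
\[ H_l(X\mid[X+W]_l)\approx H_l(X\mid[X+W]_l,X^*). \]
Apply Proposition \ref{p:group} to the law of $(X,W)$ given each value of $X^*$ (and of $Q$), and take the average. Since $(X^*,W)$ has the law of $(X,W)$, the average of the terms $d(W)$ is the left side of \eqref{e:W3}. Removing the conditioning on $X^*$ can only increase the other two entropies on the right. Since $\Gamma\kappa=\epsilon$ and $l\ge1/\kappa$, we obtain
\[ H_l(X\mid[X+W]_l)\le(\sigma+O(\epsilon))l+bH_l(W\mid[W]_0)+(1-2b)H_l(\pi_\theta W). \]
Combine this with \eqref{e:lower}, and then use \eqref{e:W1} and \eqref{e:W2}:
\begin{align*}
H_l(X)&\le(h+\rho+\sigma+O(\epsilon))l-(1-b)H_l(W\mid[W]_0)+(1-2b)H_l(\pi_\theta W)\\
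&\le(h+\sigma+O(\epsilon))l+\bigl(1-2(1-b)+(1-2b)\bigr)\rho l.
\end{align*}
The coefficient of $\rho l$ is zero. Restoring $Q$ to the notation, we have shown that
\[ \tfrac1lH_l(X\mid Q)-h_\theta(l)\le\sigma+O(\epsilon). \]
Now \eqref{e:global} with $m=l$ gives $H_n(\pi_\theta\bX)\ge H_n(\bX)-(\sigma+O(\epsilon))n$. Since $\theta$ belongs to the tree, Proposition \ref{p:tree} follows. \qed

\section{Proof of Proposition \ref{p:group}}\label{s:group}

The argument adapts Hochman's analysis of repeated convolutions \cite{Ho1,Ho2}. We use Lindeberg's form of the central limit theorem. Let $\xi_1,\ldots,\xi_k$ be independent centred random vectors in $\R^2$ with $|\xi_i|\le2$. Let $\Xi=k^{-1/2}\sum\xi_i$, and let $G$ be a centred Gaussian vector with the same covariance as $\Xi$. Then
\begin{equation}\label{e:clt}
|\E\varphi(\Xi)-\E\varphi(G)|\lesssim k^{-1/2}\|\nabla^3\varphi\|_\infty,\qquad\varphi\in C^3(\R^2).
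\end{equation}
This follows from Taylor's formula, by replacing the $\xi_i$ with Gaussians one at a time.

Let $w$ be a large integer, and put $v=4^{-w}$, $m=w^2$ and $k=2^{10m}$. For $j\ge0$, let $\Sigma_j$ be the covariance matrix of
\[ \xi^{(j)}=2^j\bigl(W-\E(W\mid[W]_j)\bigr). \]
Let $V_j\subset\R^2$ be the span of the eigenvectors of $\Sigma_j$ with eigenvalue at least $v$. Put $\chi_j=1$ if $V_j$ contains a non-steep line, and $\chi_j=0$ otherwise. We bound $H_l(X\mid[X+W]_l)$ in terms of the numbers $\dim V_j$ and $\chi_j$, and then bound their sums in terms of $W$.

\subsection{Using thinness}
Let $P_j$ be the orthogonal projection onto $V_j^\perp$. Since $\E|P_j\xi^{(j)}|^2\le2v$, (E3) gives $H_{j+w}(P_jW\mid[W]_j)=O(1)$. Write $S=[X+W]_l$, and let $0\le j\le l-w$. The pair $([X]_j,S)$ leaves $O(1)$ possibilities for $[W]_j$, and $P_jX=P_jS-P_jW+O(2^{-l})$. Hence
\[ H_{j+w}(P_jX\mid[X]_j,S)=O(1). \]

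Given $[X]_j$ and $[P_jX]_{j+w}$, the point $X$ lies in a square of side $2^{-j}$, and within $O(2^{-j-w})$ of a fixed translate of $V_j$. By Definition \ref{d:thin}, this leaves $\lesssim C2^{\gamma_jw}$ possibilities for $[X]_{j+w}$, where
\[ \gamma_j=\sigma+b\dim V_j+(1-2b)\chi_j. \]
Indeed, $\gamma_j$ equals $\sigma$, $\sigma+b$, $\sigma+1-b$ or $\sigma+1$, according as $V_j$ is $\{0\}$, a steep line, a non-steep line or $\R^2$. Thus $H_{j+w}(X\mid[X]_j,S)\le\gamma_jw+\log C+O(1)$. For $l-w<j<l$ we use the trivial bound $2w$. By (E4),
\begin{equation}\label{e:thin}
H_l(X\mid S)\le\sigma l+b\sum_{j<l}\dim V_j+(1-2b)\sum_{j<l}\chi_j+O\Bigl(\frac{l\log(2C)}w+w\Bigr).
\end{equation}

\subsection{The entropy of a repeated sum}
Let $W_0,\ldots,W_k$ be independent copies of $W$, and put $\bW=W_0-W_1-\cdots-W_k$. For independent $A_1,A_2,A_3$, data processing gives $I(A_3;A_1+A_2+A_3)\le I(A_3;A_1+A_3)$. This is the Kaimanovich--Vershik inequality \cite{KV}
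\[ H(A_1+A_2+A_3)-H(A_1+A_2)\le H(A_1+A_3)-H(A_1). \]
By iteration, $I(\bW;W_1,\ldots,W_k)=H(\bW)-H(W)\le kd(W)$. Given $W_1,\ldots,W_k$, the variable $\bW$ is a translate of $W_0$. Hence $H_0(\bW)\ge H_0(W)-O(1)$, and (E2) yields
\begin{equation}\label{e:KV}
\begin{aligned}
H_l(\bW\mid[\bW]_0)&\le H_l(W\mid[W]_0)+kd(W)+O(1),\\
H_l(\pi_\theta\bW)&\le H_l(\pi_\theta W)+kd(W)+O(1).
\end{aligned}
\end{equation}

We next bound the left sides from below. Fix $i\ge0$, put $j=i+5m$, and let $F=(W_0,[W_1]_j,\ldots,[W_k]_j)$. Let $\xi_1,\ldots,\xi_k$ be the copies of $\xi^{(j)}$ associated with $W_1,\ldots,W_k$, and let $\Xi=k^{-1/2}(\xi_1+\cdots+\xi_k)$. Since $k^{1/2}=2^{5m}$, the variable $\bW+2^{-i}\Xi$ is a function of $F$.

Given $F$, the vectors $\xi_1,\ldots,\xi_k$ are independent, centred and bounded by $2$. The conditional covariance matrix $\Sigma$ of $\Xi$ is an average of $k$ independent bounded matrices with mean $\Sigma_j$. By Chebyshev's inequality, $\|\Sigma-\Sigma_j\|\le v/20$ outside an event of probability $O(k^{-1}v^{-2})=O(1/m)$.

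Fix a value of $F$ outside this event, and let $G$ be a centred Gaussian vector with covariance $\Sigma$. The projection of $G$ to $V_j$ has variance at least $v/2$ in every direction of $V_j$. So $G$ gives mass $\lesssim v^{-1}2^{-m\dim V_j}$ to every disc of radius $O(2^{-m})$. Apply \eqref{e:clt} to a bump function at scale $2^{-m}$. The error is $O(k^{-1/2}2^{3m})=O(2^{-2m})$, so the same mass bound holds for $\Xi$.

If $\chi_j=1$, then $V_j$ contains a unit vector $e$ with $|e_1|>2|e_2|$, and thus $|\pi_\theta e|^2\ge1/5$. The quadratic form $\Sigma_j$ is then at least $v/5$ at the vector $(1,\theta)$, so $\pi_\theta G$ has variance at least $v/10$. As above, $\pi_\theta\Xi$ gives mass $\lesssim v^{-1}2^{-m}$ to every interval of length $2^{-m}$.

Averaging over $F$, we conclude that
\[ H_m(\Xi\mid F)\ge m\dim V_j-O(w)\quad\text{and}\quad H_m(\pi_\theta\Xi\mid F)\ge m\chi_j-O(w). \]
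Also $H_0(\Xi)$ and $H_0(\pi_\theta\Xi)$ are $O(1)$, by (E3). Therefore
\[ H_{i+m}(\bW\mid[\bW]_i)\ge H_{i+m}(\bW\mid F)-H_i(\bW\mid F)\ge m\dim V_{i+5m}-O(w), \]
and likewise $H_{i+m}(\pi_\theta\bW\mid[\pi_\theta\bW]_i)\ge m\chi_{i+5m}-O(w)$. Sum over $0\le i<l$, and use (E4) and $m=w^2$:
\begin{equation}\label{e:sums}
\begin{aligned}
\sum_{j<l}\dim V_j&\le H_l(\bW\mid[\bW]_0)+O(l/w+m),\\
\sum_{j<l}\chi_j&\le H_l(\pi_\theta\bW)+O(l/w+m).
\end{aligned}
\end{equation}
Insert \eqref{e:sums} and \eqref{e:KV} into \eqref{e:thin}. Choose $w=w(C,\epsilon)$ so large that the errors proportional to $l$ add up to at most $\epsilon l$. This proves Proposition \ref{p:group} with $\Gamma=O(k)$. \qed

\section{Proof of Theorem \ref{t:counter}}

The set $K$ will branch horizontally on three quarters of the scales in certain long ranges. On the remaining quarter it will branch along the kernel of some $\pi_\varphi$. For $\theta\in E$ close to $\varphi$, multiplication by $\theta-\varphi$ moves the latter digits to positions already used by the former. We use two periods in the pattern of scales. This controls the carries for long enough to give every initial segment $\varphi$ of $E$ its own range of scales.

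In this section, intervals of indices consist of integers. Let $q\ge16$ be a power of $2$ so large that $\epsilon=1/q$ satisfies
\[ \tfrac34+\max\{s-1,0\}+4\epsilon\le u. \]
Let $L_0$ be a large power of $2$, and put $L_{k+1}=2^{\epsilon L_k}$. If $L_0$ is large enough, then $\epsilon L_0\ge2$, the number $2L_k$ divides $\epsilon L_{k+1}$ for all $k$, and
\begin{equation}\label{e:room}
q^{L^\epsilon+1}L\le2^{\epsilon L},\qquad L\ge L_0.
\end{equation}

\subsection{The directions}
Define
\[ T_k=\{t\in[0,\epsilon L_{k+1}):t\bmod2L_k\in[L_k,(1+\epsilon)L_k)\},\qquad T=\bigcup_{k\ge0}T_k. \]
Then $T_k\subset[L_k,\epsilon L_{k+1})$ and $|T_k|=\epsilon^2L_{k+1}/2$. Let
\[ E=\Bigl\{\sum_{t\in T}c_t2^{-t}:c_t\in\{0,1\}\Bigr\}. \]
For $k\ge1$, we have
\[ |T\cap[0,m)|\ge\begin{cases}
|T_{k-1}|\ge\epsilon^2m/4,&L_k\le m\le2L_k,\\
\lfloor m/(2L_k)\rfloor\epsilon L_k\ge\epsilon m/4,&2L_k\le m\le\epsilon L_{k+1},\\
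|T_k|\ge\epsilon^2m/2,&\epsilon L_{k+1}\le m\le L_{k+1}.
\end{cases} \]
The mass distribution principle, applied to independent uniform digits $c_t$, gives $\Hd E\ge\epsilon^2/4$.

For $\theta\in E$, write $\theta=\sum_k\theta_k$, where $\theta_k$ collects the digits in $T_k$. For $k\ge1$, let $\Phi_k$ be the set of possible values of $\theta_0+\cdots+\theta_{k-1}$. Then $|\Phi_k|\le2^{\epsilon^2L_k}=L_{k+1}^\epsilon$. Enumerate $\Phi_k$, and assign to its $p$th element $\varphi$, $1\le p\le|\Phi_k|$, the interval
\[ I(k,\varphi)=[q^pL_{k+1},q^{p+1}L_{k+1}). \]
By \eqref{e:room}, this interval lies in $[L_{k+1},L_{k+2})$. So all the intervals $I(k,\varphi)$ are disjoint.

\subsection{The regular set}
We define numbers $\varphi_j\in[0,1]$, $j\ge0$, and a set of indices $S$. For $j\in I(k,\varphi)$, put $\varphi_j=\varphi$, and let
\[ j\in S\quad\Longleftrightarrow\quad j\bmod2L_i\in[0,L_i)\ \text{ for both }i\in\{k,k+1\}. \]
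For all other $j$, put $\varphi_j=0$ and $j\notin S$. Let $d_j=\lfloor s(j+1)\rfloor-\lfloor sj\rfloor\in\{0,1,2\}$, and set
\[ \mathcal D_j=\begin{cases}
\{(0,0)\},&d_j=0,\\
\{0\}\times\{0,1\},&d_j=1,\ j\in S,\\
\{0,1\}\times\{0\},&d_j=1,\ j\notin S,\\
\{0,1\}^2,&d_j=2.
\end{cases} \]
Finally, define the compact set
\[ K=\Bigl\{\sum_{j\ge0}2^{-j}(x_j-\varphi_jy_j,\ y_j):(x_j,y_j)\in\mathcal D_j\Bigr\}. \]

Let $\mu$ be the law of this sum when the digits are independent and uniform. A choice of the digits with $j<n$ has probability $2^{-\lfloor sn\rfloor}$, and it determines the point up to $O(2^{-n})$. Conversely, a disc of radius $2^{-n}$ is compatible with only $O(1)$ such choices. Indeed, the second coordinate leaves $O(1)$ possibilities for $(y_j)_{j<n}$, and then the first coordinate leaves $O(1)$ possibilities for $(x_j)_{j<n}$. Hence $\mu(B(z,r))\sim r^s$ for $z\in K$ and $0<r\le1$. It follows that $\mu$ is comparable to $\mathcal H^s|_K$, and that $K$ is Ahlfors $s$-regular.

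\subsection{Covering the projections}
Fix $\theta\in E$ and $k\ge1$. Let $\varphi=\theta_0+\cdots+\theta_{k-1}$, and write $I=I(k,\varphi)=[\epsilon n,n)$. Since $n\le L_{k+2}$, we have $\theta-\varphi=\theta_k+\theta_{k+1}+O(2^{-n})$. A point of $\pi_\theta(K)$ therefore has the form
\[ \sum_{j\ge0}2^{-j}\bigl(x_j+(\theta-\varphi_j)y_j\bigr)=\xi+\xi'+O(2^{-n}), \]
where
\[ \xi=\sum_{j\in I\setminus S}x_j2^{-j}+(\theta_k+\theta_{k+1})\sum_{j\in I\cap S}y_j2^{-j}\in[0,1), \]
and $\xi'$ collects the remaining terms with $j<n$.

The number $\xi'$ is determined by the digits with $j<\epsilon n$, the digits $x_j$ with $j\in I\cap S$, and the digits $y_j$ with $j\in I\setminus S$. The digits of the last two kinds vanish unless $d_j=2$, which happens for at most $\max\{s-1,0\}n$ indices $j<n$. So $\xi'$ takes at most $2^{(2\epsilon+\max\{s-1,0\})n}$ values.

To count the values of $[\xi]_n$, consider
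\[ S^\circ=\{j\in I:j\bmod2L_i\in[\epsilon L_i,(1-2\epsilon)L_i)\text{ for both }i\in\{k,k+1\}\}. \]
The endpoints of $I$ are multiples of $2L_{k+1}$, and $2L_k$ divides $\epsilon L_{k+1}$. Therefore
\[ |S^\circ|=\tfrac14(1-3\epsilon)^2(1-\epsilon)n\ge(\tfrac14-2\epsilon)n. \]

We claim that the $j$th binary digit of $\xi$ is zero for every $j\in S^\circ$. Expand $\xi$ as a sum of powers $2^{-r}$, with repetitions. The terms with $r<j$ add up to a multiple of $2^{1-j}$. So it suffices to show that the terms with $r\ge j$ add up to less than $2^{-j}$.

In the first sum defining $\xi$, we have $r\in I\setminus S$. Thus $r\ge j$ forces $r>j+2\epsilon L_k$, and these terms contribute at most $2^{-j-2\epsilon L_k}$.

A term coming from $\theta_i$, $i\in\{k,k+1\}$, has $r=j'+t$ with $j'\in I\cap S$ and $t\in T_i$. Hence $r\bmod2L_i\notin[\epsilon L_i,L_i)$, and $r\ge j$ forces $r>j+2\epsilon L_i$. Each such $r$ occurs at most $|T_i|\le L_{i+1}=2^{\epsilon L_i}$ times. So these terms contribute at most $2^{-j-\epsilon L_i}$.

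Since $\epsilon L_0\ge2$, the three contributions add up to at most $\frac34\cdot2^{-j}$, and the claim follows. Thus $[\xi]_n$ takes at most $2^{n-|S^\circ|}\le2^{(3/4+2\epsilon)n}$ values. Altogether,
\[ N_{2^{-n}}(\pi_\theta(K))\lesssim2^{(3/4+\max\{s-1,0\}+4\epsilon)n}\le2^{un}. \]
Since $n\to\infty$ as $k\to\infty$, the lower box dimension of $\pi_\theta(K)$ is at most $u$. \qed

\end{document}
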